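\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amssymb,mathtools}
\usepackage[margin=2cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\br}[1]{\langle#1\rangle}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\spa}{\mathrm{sp}}
\newcommand{\vol}{\mathrm{vol}}
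\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Riem}{Riem}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\dv}{div}
\newcommand{\pstep}[1]{\par\smallskip\textbf{#1.}\ }

\title{Global stability of Minkowski space in ghost-free bimetric gravity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the vacuum equations of Hassan--Rosen bimetric gravity, which couple a massless and a massive graviton in $3+1$ dimensions. For every positive graviton mass and all values of the remaining couplings, we prove that small perturbations of Minkowski space which are Schwarzschild outside a ball give rise to global solutions. Both metrics are causally geodesically complete, and their difference decays at the Klein--Gordon rate. The proof rests on an algebraic identity among the constraints, which yields energy estimates without loss of derivatives, and on sharp decay of the massive field and of the connection forms.
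\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation and Main Result}
We study pairs of Lorentzian metrics $g_+,g_-$ on $\R^{1+3}$ that are critical points of the action
\begin{equation}\label{eq:action}
\sum_\pm a_\pm\int\Scal(g_\pm)\,dv_{g_\pm}+\int\Big(2a_+a_-m^2\,\mathsf s_2(\theta)+b_3\,\mathsf s_3(\theta)+b_4\,\mathsf s_4(\theta)\Big)dv_{g_-},\qquad \theta=\sqrt{g_-^{-1}g_+}-1.
\end{equation}
Here $\mathsf s_n(\theta)$ is the $n$-th elementary symmetric function of the eigenvalues of $\theta$, the weights $a_\pm>0$ are normalized by $a_++a_-=1$, and $m>0$, $b_3,b_4\in\R$. In terms of
\begin{equation}\label{eq:gphi}
g=a_+g_++a_-g_-,\qquad \phi=g_+-g_-,
\end{equation}
the Euler--Lagrange equations take the form
\begin{equation}\label{eq:BG}
\Ric(g_\pm)=\mp\frac{a_\mp m^2}{2}\Big(\phi+\frac12\,g\tr_g\phi\Big)+O(\phi^2),
\end{equation}
where the last term contains no derivatives.

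This is the bimetric theory of Hassan and Rosen \cite{HR}. It extends the massive gravity of de Rham, Gabadadze and Tolley \cite{dRGT}, in which one of the two metrics is frozen. A generic interaction between two metrics excites an additional mode of negative energy \cite{BD}. The special form of \eqref{eq:action} produces constraints that remove this mode, and for this reason the theory is called ghost-free.

Our subject is the nonlinear stability of the vacuum $g_+=g_-=\eta$, where $\eta$ is the Minkowski metric.

\begin{thm}\label{thm:main}
Let $a_\pm,m,b_3,b_4$ be as above and let $r_0,\delta>0$. There exist $N_0\in\N$ and $\eps_0>0$ such that the following holds for $0<\eps\le\eps_0$. Consider a smooth initial data set for \eqref{eq:BG} on $\R^3$ which is $\eps$-close to the trivial one in $C^{N_0}$. Assume that for $|x|\ge r_0$ both metrics have the data of one Schwarzschild metric of mass $0\le M\le\eps$. Then these data are induced on $\{t=0\}$ by a smooth solution $(g_+,g_-)$ on $\R^{1+3}$. Both metrics are causally geodesically complete, and
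\begin{equation}\label{eq:maindecay}
|g_\pm-\eta|\lesssim\eps\br t^{-1+\delta},\qquad |g_+-g_-|\lesssim\eps\br t^{-\frac32},\qquad |\Riem(g_\pm)|\lesssim\eps\br t^{-1}.
\end{equation}
\end{thm}

To our knowledge this is the first proof of nonlinear stability of Minkowski space in bimetric gravity. Initial data sets are defined in Section \ref{sec:coframe}, and a more detailed statement is Theorem \ref{thm:precise}. Some comments are in order.

\pstep{(1) Parameters and the two gravitons} The general Hassan--Rosen interaction is $\sum_{n=0}^4b_n\mathsf s_n(\theta)\,dv_{g_-}$, and $(\eta,\eta)$ is a solution exactly when $b_0=b_1=0$. Flat vacua with proportional metrics reduce to this case by a constant rescaling. Thus the only condition on the theory is $m^2>0$. At the linear level, $g-\eta$ solves the linearized Einstein equations and $\phi$ solves the Fierz--Pauli equations of mass $m$. The rate for $\phi$ in \eqref{eq:maindecay} is that of linear Klein--Gordon waves. Our constants are not uniform as $m\to0$.

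\pstep{(2) The class of data} No symmetry is assumed. The condition at infinity is the one under which stability was first proved in wave coordinates for the Einstein vacuum equations \cite{LR} and for the Einstein--Klein--Gordon system \cite{LM16}. We do not treat general asymptotically flat tails. In Appendix \ref{app:data} we construct an infinite-dimensional family of admissible data in which both gravitons are excited.

\pstep{(3) Related works on the Cauchy problem} For bimetric gravity, Kocic \cite{Koc} analyzed the propagation of the constraints. A BSSN formulation was derived in \cite{TKHM}, where its well-posedness was left open. For massive gravity with the minimal mass term, Ko\.zuszek and Wiseman \cite{KW} found a formulation which is strongly hyperbolic at Minkowski space. They verified the hyperbolicity condition on nearby backgrounds at generic points and directions, and conjectured well-posedness there. One source of difficulty is that the characteristic cones of the different helicities coincide in the vacuum and split on general backgrounds, see \cite{DSWZ,KW,dRKTW}. As we know of no local existence theorem that could be quoted, we prove the one we need in Appendix \ref{app:local}.

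\pstep{(4) The question of stability} For general interactions between two metrics, Damour and Kogan \cite{DK} suggested that small excitations of the vacuum would typically leave the asymptotically flat regime. In ghost-free massive gravity, Volkov \cite{Vol1,Vol2} found solutions of the constraints whose energy is negative and unbounded below. These are not both regular and asymptotically flat, and he argued that they should not destabilize flat space. For the ghost-free bimetric theory, Theorem \ref{thm:main} shows that flat space is indeed stable within our class of data.

\pstep{(5) Related results in general relativity} The stability of Minkowski space for the Einstein vacuum equations is due to Christodoulou and Klainerman \cite{CK}, and a proof in wave coordinates to Lindblad and Rodnianski \cite{LR}. These equations are the case $g_+=g_-$ of \eqref{eq:BG}. Massive scalar fields were treated by LeFloch and Ma \cite{LM16}, Wang \cite{Wan}, and Ionescu and Pausader \cite{IP22}; see also \cite{LM23} for $f(R)$ gravity. There the massive field solves a scalar Klein--Gordon equation on the spacetime metric. In our setting a Klein--Gordon equation for $\phi$ appears only after differentiating the field equations, and its nonlinearity contains up to six derivatives.

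\subsection{Outline of the Proof}
We use two formulations of the equations. One shows the dispersion but loses derivatives. The other loses no derivatives but gives no decay. A bootstrap argument combines them.

\pstep{Symmetric structure} We work with coframes \cite{HiR} and write the constraints as differential forms, as was done for massive gravity in \cite{DMZ,DSWZ}. The unknown $U$ consists of the difference of the coframes, the difference of the connections, and the two curvatures. It takes values in a $45$-dimensional manifold, cut out by algebraic relations which come in pairs $(\cA,\cA^*)$. The main observation is that $\sum\cA\wedge\cA^*=0$ holds as a formal identity of degree six (Lemma \ref{lem:identity}). Differentiating it twice shows that the first order system for $U$ is symmetric hyperbolic. The resulting energy plays the role of the Bel--Robinson tensor. For free massive spin two fields such a tensor was considered in \cite{DF}.

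\pstep{Dispersive formulation} In wave coordinates for $g$, the fields $h=g-\eta$ and $\phi$ solve a system of wave and Klein--Gordon equations (Lemma \ref{lem:WKG}). We estimate eight Lorentz boosts of them on hyperboloids, in the tradition of \cite{Kla,LM16}. Ordinary derivatives are recovered by interpolation with a crude bound at very high order, at the price of a small power of time. This trade is common for quasilinear dispersive equations, see e.g.\ \cite{IP14}. As a consequence we never commute the symmetric system with weighted vector fields.

\pstep{Sharp decay} Two estimates allow no loss. The first is $|\phi|\lesssim\eps t^{-3/2}$, which we obtain by integration along rays, following \cite{Kla,LM16}. The second is the bound $\eps t^{-1}$ for the coefficients in the high order energy estimate. One component of $\partial h$ is expected to miss this rate by a logarithm \cite{LR}. That component drops out of the connection forms of a symmetric coframe, and only those forms enter the energy estimate.

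\pstep{Weighted estimates} For $h$ we use the dilation multiplier of Morawetz. Its energy scales like a field of size $t^{-1}$, which is the size of the field generated by $\phi$; compare the energies in \cite{HV}. This controls the undifferentiated factors of $h$ in the equation for $\phi$, and all weighted energies grow only by small powers.

\subsection{Plan of the Article}
\textbf{Section \ref{sec:setup}} introduces the two formulations and reduces Theorem \ref{thm:main} to the bootstrap Proposition \ref{prop:bootstrap}. Pointwise decay is derived in \textbf{Section \ref{sec:decay}}, the high order bounds in \textbf{Section \ref{sec:energy}}, and the bounds on boosts in \textbf{Section \ref{sec:weighted}}. \textbf{Section \ref{sec:algebra}} is purely algebraic and constructs the symmetrizer. Local existence is proved in \textbf{Appendix \ref{app:local}}, and initial data are constructed in \textbf{Appendix \ref{app:data}}.

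\section{Set-up and Main Result}\label{sec:setup}
By scaling we take $m=1$. We may assume $r_0\ge1$ and $\delta\le10^{-2}$, and we write $\kappa=a_+a_-$ and $r=|x|$.

\subsection{Coframe Formulation}\label{sec:coframe}
Frame indices $a,b,\dots\in\{0,\dots,3\}$ are moved with $\eta=\mathrm{diag}(-1,1,1,1)$, and $\epsilon_{0123}=1$. We often omit the sign $\wedge$. Brackets denote contraction with $\epsilon$, so that for instance $\br{Ree}=\epsilon_{abcd}R^{ab}e^ce^d$.

Let $e=e_-$ be an orthonormal coframe for $g_-$, with dual frame $E_a$. Then $e_+=e_-\circ\sqrt{g_-^{-1}g_+}$ is the orthonormal coframe for $g_+$ close to $e_-$ for which the two-form
\[
\sigma=\eta_{ab}\,e_+^ae_-^b
\]
vanishes. Let $\omega_\pm$ be the connection forms and $R_\pm=d\omega_\pm+\omega_\pm\omega_\pm$ the curvature forms, and put $\theta=e_+-e_-$ and $K=\omega_+-\omega_-$. Twice the Lagrangian in \eqref{eq:action} is
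\[
L=\sum_\pm a_\pm\br{R_\pm e_\pm e_\pm}+W,\qquad W=\kappa\br{\theta\theta ee}+\tfrac{b_3}3\br{\theta\theta\theta e}+\tfrac{b_4}{12}\br{\theta\theta\theta\theta}=:\sum_{p=0}^4c_p\br{e_+^pe_-^{4-p}}.
\]
We define the three-forms
\begin{equation}\label{eq:EV}
\begin{aligned}
\cE_a^\pm&=\frac{\partial L}{\partial e_\pm^a}=2a_\pm\epsilon_{abcd}e_\pm^bR_\pm^{cd}\pm2\kappa\,\epsilon_{abcd}\theta^be^ce^d+O(\theta^2),\\
V&=-\sum_{p=1}^3\frac{p(4-p)}2c_p\br{Ke_+^{p-1}e_-^{3-p}}=\kappa\br{Kee}+O(|K||\theta|),
\end{aligned}
\end{equation}
where derivatives with respect to forms are taken from the left. The Euler--Lagrange equations of \eqref{eq:action} are equivalent to
\begin{equation}\label{eq:forms}
de_\pm+\omega_\pm e_\pm=0,\qquad\sigma=0,\qquad\cE^\pm=0,\qquad V=0,
\end{equation}
see \cite{HiR}. The last equation follows from the others (Lemma \ref{lem:identity}). We normalize the Hodge star by $X\wedge*X'=\eta(X,X')\vol$, with $\vol=e^0e^1e^2e^3$. For a curvature tensor $R$ with Einstein tensor $G$, and for symmetric $\theta$, we have
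\begin{equation}\label{eq:hodge}
\epsilon_{abcd}e^bR^{cd}=-2*(G_{ab}e^b),\qquad\epsilon_{abcd}\theta^be^ce^d=-2*(\theta_a-e_a\tr\theta).
\end{equation}
Since $\phi=2\theta+O(\theta^2)$, this turns $\cE^\pm=0$ into \eqref{eq:BG}.

An \emph{initial data set} is a collection of one-forms $(e_\pm^a,\omega_\pm^{ab})$ on $\R^3$ which satisfies \eqref{eq:forms} on $\R^3$, with $e_-^0=0$ and $(e_-^1,e_-^2,e_-^3)$ a coframe. Every solution induces such data on a spacelike slice, after a Lorentz rotation which makes $E_0$ normal to the slice. The equations $\cE^\pm=0$ are then the Hamiltonian and momentum constraints of the two metrics, and $V=0$ is the additional constraint of the ghost-free theory.

We write the Schwarzschild metric in wave coordinates,
\[
g_M=-\frac{r-M}{r+M}dt^2+\gamma_M,\qquad\gamma_M=\frac{r+M}{r-M}dr^2+(r+M)^2g_{\mathbb S^2}.
\]
The hypotheses of Theorem \ref{thm:main} are that for $r\ge r_0$ the data are those induced by $g_+=g_-=g_M$ on a slice of constant $t$, and that
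\begin{equation}\label{eq:small}
0\le M\le\eps,\qquad\norm{e_+^0}_{C^{N_0}}+\norm{e_\pm^i-dx^i}_{C^{N_0}}+\norm{\omega_\pm}_{C^{N_0}}\le\eps.
\end{equation}

Let $U=(\theta,K,R_+,R_-)\in\R^{112}$, with all components taken in the coframe $e$, and let $\nabla$ be the Levi-Civita connection of $g_-$. The structure equations and Bianchi identities of the two metrics read
\begin{equation}\label{eq:first}
e^a\wedge\nabla_aU=\cS(U):=\big(-Ke_+,\;R_+-R_--KK,\;R_+K-KR_+,\;0\big).
\end{equation}
The next proposition, proved in Section \ref{sec:algebra}, symmetrizes this system. We write $\Theta$ for a collection of forms of the same type as $\cS(U)$.

\begin{prop}[Symmetric structure]\label{prop:sym}
There are a Lorentz invariant subspace $\cV\subset\R^{112}$ and a smooth map $\Psi(w)=w+O(|w|^2)$ from a neighbourhood of $0\in\cV$ to $\R^{112}$, equivariant under the Lorentz algebra, such that every solution with small $U$ satisfies $U=\Psi(w)$ for a tensor field $w$. Moreover, there are bilinear forms $\cN_w(\Theta,v)$, $v\in\cV$, smooth in $w$, such that $A_w^a(v,v'):=\cN_w(e^a\wedge\Psi'(w)v,v')$ satisfies:
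\begin{enumerate}
\item $A_w^a$ is symmetric;
\item $\xi_aA_w^a(v,v)\ge\big(c(\xi_0-|\vec\xi|)-C|w|\xi_0\big)|v|^2$ whenever $\xi_0\ge|\vec\xi|$, with constants $c,C>0$;
\item $\cN_0(\cS'(0)v,v)=0$ for all $v\in\cV$.
\end{enumerate}
\end{prop}

We say that a solution is in \emph{Gaussian gauge} if $e^0=dt$, $E_0=\partial_t$ and $\omega_-(\partial_t)=0$. We also introduce the exterior Schwarzschild region
\[
\mathcal O=\{r\ge r_0,\ t-r-r_0/r\le2\}.
\]

\begin{prop}[Local existence]\label{prop:local}
Consider smooth initial data which are Schwarzschild outside a compact set, with $0\le M\ll1$, and for which $(\theta,K,R_\pm)$ is pointwise small. They are induced by a smooth solution on a slab around the initial slice. In Gaussian gauge it solves a symmetric hyperbolic system, and it is unique among solutions with small $U$. If the data contain the slice $\mathcal O\cap\{t=T\}$ of Schwarzschild space, with $T\ge r_0+3$, then the solution agrees with $(g_M,g_M)$ on the part of $\mathcal O\cap\{t\ge T\}$ covered by the slab.
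\end{prop}

This is proved in Appendix \ref{app:local}.

\subsection{Dispersive Formulation}
We use coordinates with $\Box_gx^\mu=0$, for $g$ as in \eqref{eq:gphi}, and set
\[
h=g-\eta,\qquad H_0=|\det g|^{\frac12}-1,\qquad H^{\mu\nu}=|\det g|^{\frac12}g^{\mu\nu}-\eta^{\mu\nu},\qquad\cP=\Box+H^{\mu\nu}\partial_\mu\partial_\nu,
\]
where $\Box=-\partial_t^2+\Delta$. The coordinate condition is
\begin{equation}\label{eq:gauge}
\partial_\mu H^{\mu\nu}=0.
\end{equation}
In schematic formulas $c(\cdot)$ is a smooth function and finite sums are understood. We write $\cQ_n$ for terms $c(\partial^{\le n}h,\partial^{\le n}\phi)\,\partial^{\le n}\phi\,\partial^{\le n}\phi$.

\begin{lem}\label{lem:WKG}
Let $P(k,k')=\frac14\tr_\eta k\tr_\eta k'-\frac12k^{\alpha\beta}k'_{\alpha\beta}$. A solution in these coordinates satisfies
\begin{align}
\cP h_{\mu\nu}&=F_{\mu\nu}+\cQ_2,\qquad F_{\mu\nu}=P(\partial_\mu h,\partial_\nu h)+Q_{\mu\nu}(\partial h,\partial h)+c(h)\,h\,\partial h\,\partial h,\label{eq:W}\\
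\cP\phi-(1+H_0)\phi&=c(h,\partial h)\,\partial^{\le1}\partial h\,\partial^{\le1}\phi+\cQ_6,\label{eq:KG}
\end{align}
where $Q_{\mu\nu}$ is a linear combination of the classical null forms.
\end{lem}

\begin{proof}
In this proof covariant derivatives $\tilde\nabla$ and traces refer to $g$. We have $g_\pm=g\pm a_\mp\phi$, and therefore $\Ric(g_\pm)=\Ric(g)\pm a_\mp\Ric'\phi+\cQ_2$ with
\[
2(\Ric'\phi)_{\mu\nu}=\tilde\nabla^\alpha\tilde\nabla_\mu\phi_{\nu\alpha}+\tilde\nabla^\alpha\tilde\nabla_\nu\phi_{\mu\alpha}-\tilde\nabla^\alpha\tilde\nabla_\alpha\phi_{\mu\nu}-\tilde\nabla_\mu\tilde\nabla_\nu\tr\phi.
\]
The weighted mean and the difference of the equations \eqref{eq:BG} are
\begin{equation}\label{eq:meandiff}
\Ric(g)=\cQ_2,\qquad2\Ric'\phi+\phi+\tfrac12g\tr\phi=\cQ_2.
\end{equation}
By \cite[Section 3]{LR}, in wave coordinates $g^{\alpha\beta}\partial_\alpha\partial_\beta h_{\mu\nu}+2\Ric(g)_{\mu\nu}$ has the form stated for $F_{\mu\nu}$. Multiplication by $1+H_0$ preserves this form, which gives \eqref{eq:W}.

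By the linearized Bianchi identity, the operator $\dv-\frac12d\tr$ maps $\Ric'\phi$ to a sum of contractions of $\Ric(g)\otimes\tilde\nabla\phi$ and $\tilde\nabla\Ric(g)\otimes\phi$. Applied to the second equation in \eqref{eq:meandiff}, it gives $\dv\phi-d\tr\phi=\cQ_3$. The trace of the same equation is $2\dv(\dv\phi-d\tr\phi)+3\tr\phi=\cQ_2$. Hence $\tr\phi=\cQ_4$ and $\dv\phi=\cQ_5$. After commuting derivatives in $\Ric'\phi$ we find that $\tilde\nabla^\alpha\tilde\nabla_\alpha\phi-\phi$ is a contraction of $\Riem(g)\otimes\phi$ plus $\cQ_6$. In coordinates this is \eqref{eq:KG}.
\end{proof}

\subsection{Localizations}
We place the data at $t_0=r_0+3$, and we put $t_1=10t_0^2$ and
\[
q=t-r,\qquad s=\sqrt{t^2-r^2}.
\]
The set $\{t\ge t_0,\ q\le2\}$ lies in $\mathcal O$. In $\{q\ge1\}$ we have $q\le s\le t\le s^2$ and $s^2\sim qt$.

Fix a smooth, concave, nondecreasing function $\chi$ on $[0,\infty)$ with $\chi(z)=z$ for $z\le\frac1{16}$ and $\chi$ constant for $z\ge\frac14$. Define
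\[
\tau=t\sqrt{1-\chi(r^2/t^2)},\qquad\Omega_T=\{t\ge t_0,\ \tau\le T\},\qquad T\ge t_1.
\]
Then $\tau\sim t$ and $|\partial_r\tau|\le\frac23\partial_t\tau$. The level sets of $\tau$ are hyperboloids for $r\le t/4$ and are flat for $r\ge t/2$. Along each hyperboloid, $\tau$ is nondecreasing in $r$.

For $t_0\le s\le T$, let $\cH_s$ be the part of the hyperboloid of radius $s$ in $\Omega_T\cap\{q\ge1\}$, and let
\[
\norm\psi_s^2=\int_{\cH_s}|\psi|^2dx.
\]
Thus $\cH_s$ is a graph over a ball of radius at least $s/4$. We cut it into $O(\log s)$ \emph{dyadic pieces}. These are graphs over a ball or an annulus of width $\sim\lambda$, on which $t\sim\lambda$.

\pstep{Vector fields} Let $Z_i=x^i\partial_t+t\partial_i$ be the boosts, $Z^I$ their products, and $S=x^\mu\partial_\mu=s\partial_s$. Note that $[S,Z_i]=0$. We write $\bar\partial$ for linear combinations of $t^{-1}S$ and $t^{-1}Z_i$ with coefficients smooth in $x/t$. Schematically, $[Z,\partial]=\partial$ and $[Z,\bar\partial]=\bar\partial$. Let $\zeta=dq=(1,-x/r)$. From $\partial_i=t^{-1}(Z_i-x^i\partial_t)$ and $S=(s^2/t)\partial_t+(x^i/t)Z_i$ we get
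\begin{equation}\label{eq:split}
\partial_\mu=\zeta_\mu\partial_t+\bar\partial\quad\text{for }r\ge t/2,\qquad\partial_\mu=\bar\partial\quad\text{for }r\le3t/4.
\end{equation}
Inside the light cone $\eta=-ds^2+s^2g_\HH$, where $\HH$ is the unit hyperboloid, and $s^2\Box=-S^2-2S+\Delta_\HH$. We define
\[
|\psi|_1=|\psi|+|S\psi|+|\nabla_\HH\psi|,\qquad|\psi|_2=|Z^{\le1}\psi|_1+s^2|\Box\psi|.
\]
We have $|\nabla_\HH\psi|\lesssim|Z\psi|\lesssim(t/s)|\nabla_\HH\psi|$, and so
\begin{equation}\label{eq:one}
q|\partial\psi|+s|\bar\partial\psi|+(s/t)|Z\psi|\lesssim|\psi|_1.
\end{equation}

For a symmetric tensor $k^{\mu\nu}$, let $[k]$ be the size of its components in an $\eta$-orthonormal frame containing $\partial_s$. Each unit vector on $\HH$ is the value at its base point of a constant combination $X$ of the $Z_i$ with $|\nabla_\HH X|\lesssim1$ there. Hence in such a frame all components of the Hessian of $\psi$ other than $\partial_s^2\psi$ are $O(s^{-2}|Z^{\le1}\psi|_1)$. The remaining one is determined by $\Box\psi$. This gives
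\begin{equation}\label{eq:hess}
|S\psi|_1\lesssim|\psi|_2,\qquad s^2|k^{\mu\nu}\partial_\mu\partial_\nu\psi|\lesssim[k]\,|\psi|_2.
\end{equation}
For $r\ge t/2$, each element of the dual coframe is $O(t/s)\zeta+O(1)$. With $k^{\zeta\zeta}=k^{\mu\nu}\zeta_\mu\zeta_\nu$ we obtain
\begin{equation}\label{eq:bracket}
[k]\lesssim(t/s)^2|k^{\zeta\zeta}|\,\mathbf 1_{r\ge t/2}+(t/s)|k|.
\end{equation}

In the graph coordinates on $\cH_s$ we have $Z_i=t\,\partial/\partial x^i$. After rescaling, the inequalities of Agmon and Moser give on each dyadic piece
\begin{align}
\norm\psi_{L^\infty}^2&\lesssim\lambda^{-3}\norm{Z^{\le1}\psi}_{L^2}\norm{Z^{\le2}\psi}_{L^2},\label{eq:agmon}\\
\norm{Z^{\le k}(c(x/t,u)\psi\psi')}_{L^2}&\lesssim\norm\psi_{L^\infty}\norm{Z^{\le k}\psi'}_{L^2}+\norm{\psi'}_{L^\infty}\norm{Z^{\le k}\psi}_{L^2}+\norm\psi_{L^\infty}\norm{\psi'}_{L^\infty}\norm{Z^{\le k}u}_{L^2},\label{eq:moser}
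\end{align}
provided $u$ is small in $L^\infty$.

\subsection{Norms and Main Result}
We fix the parameters
\[
\delta_k=4^{k-9}\delta\quad(0\le k\le8),\qquad N_1\gg\delta_0^{-1},\qquad N_2\gg N_1^2,\qquad N_0=N_2+20.
\]
Implicit constants may depend on these, on $r_0$ and on the couplings. We set $\eps_1=C_1\eps$, where $C_1$ is large compared with all implicit constants, and we choose $\eps_0$ last. In wave coordinates we always use the symmetric coframe $e^a=(\sqrt{\eta^{-1}g_-})^a{}_\mu dx^\mu$.

\begin{thm}\label{thm:precise}
Data as in \eqref{eq:small} with $\eps\le\eps_0$ are induced on $\{t=t_0\}$ by a smooth solution on $[t_0,\infty)\times\R^3$ which satisfies \eqref{eq:gauge} and equals $(g_M,g_M)$ in $\mathcal O$. It obeys
\begin{equation}\label{eq:precise}
|h|\lesssim\eps t^{-1+\delta},\qquad|\partial^{\le4}\phi|\lesssim\eps t^{-\frac32},\qquad|\omega_\pm|+|R_\pm|\lesssim\eps t^{-1}.
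\end{equation}
\end{thm}

We start with a fixed time interval. By Proposition \ref{prop:local} and Cauchy stability for symmetric hyperbolic systems \cite{Kat}, for small $\eps$ the solution exists for Gaussian time $3t_1$ and stays $O(\eps)$-close to the vacuum. We solve $\Box_gx^\mu=0$ with initial values $(t_0,x)$. The initial normal derivatives are chosen $O(\eps)$-close to $(1,0)$ and equal to those of the Schwarzschild coordinates for $r\ge r_0$. The boundary of $\mathcal O$ is spacelike, so in $\mathcal O$ we recover the Schwarzschild coordinates. We obtain a solution in wave coordinates with
\begin{equation}\label{eq:start}
|\partial^{\le N_2+6}(h,\phi)|\lesssim\eps\ \text{ in }\Omega_{t_1},\qquad g_\pm=g_M\ \text{ in }\mathcal O.
\end{equation}

\begin{prop}\label{prop:bootstrap}
Let $T\ge t_1$, and consider a smooth solution on $\Omega_T$ satisfying \eqref{eq:gauge} and \eqref{eq:start}. Assume that
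\begin{align}
\big\lVert t^{-\frac12}|Z^{\le k}h|_1\big\rVert_s+\norm{\partial^{\le2}Z^{\le k}\phi}_s&\le\eps_1s^{\delta_k},\qquad0\le k\le8,\quad t_0\le s\le T,\label{eq:B1}\\
|\partial^{\le N_1}(h,\phi)|&\le\eps_1t^4\qquad\text{in }\Omega_T.\label{eq:B2}
\end{align}
Then the following statements hold.
\begin{enumerate}
\item The bounds \eqref{eq:precise} hold in $\Omega_T$ with $\eps_1$ in place of $\eps$. Every derivative of $(h,\phi)$ is bounded in terms of the data and an upper bound for $T$.
\item The bounds \eqref{eq:B1} and \eqref{eq:B2} hold with $\eps_1/2$ in place of $\eps_1$.
\end{enumerate}
\end{prop}

\begin{proof}
The decay estimates are \eqref{eq:pointwise}, Proposition \ref{prop:KGdecay} and Corollary \ref{cor:connection}. Corollary \ref{cor:high} bounds all derivatives and gives \eqref{eq:B2} with the constant $C\eps$. Propositions \ref{prop:massless} and \ref{prop:massive} give \eqref{eq:B1} with the constant $C(\eps+\eps_1^{3/2})$. Both constants are at most $\eps_1/2$ if $C_1$ is large and $\eps_0$ is small.
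\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:precise}]
Let $T^*$ be the supremum of those $T$ for which the solution extends to $\Omega_T$ and satisfies the assumptions of Proposition \ref{prop:bootstrap}. By \eqref{eq:start}, $T^*\ge t_1$. Suppose that $T^*<\infty$. By (1) the solution extends smoothly to $\Omega_{T^*}$, and it induces on $\{\tau=T^*\}$ data to which Proposition \ref{prop:local} applies. By uniqueness, the resulting local solution agrees with the given one to the past of this slice.

We continue the coordinates by solving $\Box_gx^\mu=0$. They remain a chart near the slice and agree with the Schwarzschild coordinates in $\mathcal O$. Thus the solution extends to $\Omega_T$ for some $T>T^*$. As $\Omega_T\cap\{q\ge1\}$ is compact, (2) implies \eqref{eq:B1} and \eqref{eq:B2} for $T$ close to $T^*$. This is a contradiction, so $T^*=\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
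We apply Theorem \ref{thm:precise} in both time directions and translate $t_0$ to $0$. This gives the solution and \eqref{eq:maindecay}. Consider a future directed causal geodesic of $g_\pm$ with affine parameter $\lambda$, and let $v^a$ be the components of its tangent in the coframe $e_\pm$. Then $|v^a|\le v^0\sim dt/d\lambda$. The geodesic equation and \eqref{eq:precise} give $|dv^0/dt|\lesssim\eps\br t^{-1}v^0$, whence $v^0\lesssim\br t^{C\eps}$. So the geodesic can be continued until $t\to\pm\infty$, and then $\lambda\to\pm\infty$.
\end{proof}

\section{Decay Estimates}\label{sec:decay}
In Sections \ref{sec:decay}--\ref{sec:weighted} we work under the assumptions of Proposition \ref{prop:bootstrap}. By \eqref{eq:start}, the estimates of this section need a proof only for $q\ge2$ and $t\ge t_1$. Those involving $s$ or $q$ are stated for $q\ge1$. We first show that ordinary derivatives cost very little.

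\begin{lem}\label{lem:interp}
For $|\alpha|\le12$ and $k\le8$ we have
\begin{equation}\label{eq:L2more}
\norm{t^{-\frac12}\partial^\alpha Z^{\le k}h}_s+\norm{t^{-\frac12}q\,\partial^\alpha\partial Z^{\le k}h}_s+\norm{\partial^\alpha Z^{\le k}\phi}_s\lesssim\eps_1s^{\delta_k+\delta_0/2}.
\end{equation}
For $|\alpha|\le12$ and $|I|\le5$ we have
\begin{equation}\label{eq:pointwise}
|\partial^\alpha Z^Ih|_1+t|\bar\partial\partial^\alpha Z^Ih|\lesssim\eps_1t^{-1}s^\delta,\qquad|\partial\partial^\alpha Z^Ih|\lesssim\eps_1s^{-2+\delta},\qquad|\partial^\alpha Z^I\phi|\lesssim\eps_1t^{-\frac32}s^\delta.
\end{equation}
\end{lem}

\begin{proof}
We may assume $s\ge2t_0$. Take a dyadic piece of $\cH_s\cap\{q\ge2\}$, and let $G$ be the set swept out by lowering it by at most $1$ in $t$. This is a uniformly Lipschitz subset of $\Omega_T\cap\{q\ge1\}$, on which $t\sim\lambda$ and $q\sim s^2/\lambda$. It meets only hyperboloids with $s/2\le s'\le s$ and $s-s'\lesssim\lambda/s$. Since $dt\,dx=(s'/t)\,ds'dx$, we get $\norm\psi_{L^2(G)}\lesssim\sup_{s'}\norm{\mathbf 1_G\psi}_{s'}$.

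Let $\psi$ be one of $\lambda^{-1/2}Z^Ih$, $\lambda^{-3/2}s^2\partial Z^Ih$, $Z^I\phi$, with $|I|\le k$, and let $n=N_1-9$. By \eqref{eq:B1}, \eqref{eq:one} and \eqref{eq:B2},
\[
\norm\psi_{L^2(G)}\lesssim\eps_1s^{\delta_k},\qquad\norm\psi_{H^n(G)}\lesssim\eps_1\lambda^{20}\lesssim\eps_1s^{40}.
\]
Interpolation gives $\norm\psi_{H^{13}(G)}\lesssim\eps_1s^{\delta_k+\delta_0/4}$. We apply the trace theorem and sum over the $O(\log s)$ pieces to get \eqref{eq:L2more}.

Next, \eqref{eq:agmon} and \eqref{eq:B1} bound $t|Z^{\le6}h|$, $t|SZ^{\le6}h|$ and $t^{3/2}|Z^{\le6}\phi|$ by $C\eps_1s^{\delta_8}$. Interpolation with \eqref{eq:B2} in $L^\infty(G)$ gives the same bounds for twelve more derivatives, with $\delta$ in place of $\delta_8$. Together with \eqref{eq:one} this yields \eqref{eq:pointwise}.
\end{proof}

Since $Z_i$ is a Killing field of $\eta$, for any function $\psi$ we have
\begin{equation}\label{eq:comm}
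\cP Z^I\psi=Z^I\cP\psi-\sum_{I_1+I_2=I,\ |I_1|\ge1}(\mathcal L_Z^{I_1}H)^{\mu\nu}\partial_\mu\partial_\nu Z^{I_2}\psi,
\end{equation}
where $\mathcal L_Z$ is the Lie derivative. The coordinate condition controls the coefficients.

\begin{lem}\label{lem:gauge}
For $|I|\le8$ there is a function $Y_I$ such that
\begin{equation}\label{eq:Y}
[\mathcal L_Z^IH]\lesssim\eps q^{-1}+(t/s)Y_I,\qquad\norm{t^{-\frac12}Y_I}_s\lesssim\eps_1s^\delta.
\end{equation}
Moreover,
\begin{equation}\label{eq:Hlow}
[\mathcal L_Z^{\le5}H]+[SH]\lesssim\eps_1\big(q^{-1}+s^{-1+2\delta}\big),\qquad|Z^{\le4}h|_2\lesssim\eps_1t^{-1}s^{2\delta},
\end{equation}
where $S$ acts on the Cartesian components of $H$.
\end{lem}

\begin{proof}
Let $k$ be $\mathcal L_Z^IH$ or $SH$. Then $\partial_\mu k^{\mu\nu}=0$, so \eqref{eq:split} gives
\begin{equation}\label{eq:dtk}
|\partial_tk^{\zeta\zeta}|\lesssim|\bar\partial k|\lesssim s^{-1}|k|_1\qquad\text{for }r\ge t/2.
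\end{equation}
We integrate at fixed $x$, starting from $q=1$, where $|k|\lesssim\eps/t$. Along this segment $t'\sim t$ and $dt'=s'ds'/t'$. By \eqref{eq:bracket},
\[
[k]\lesssim\frac\eps q+\frac tsY,\qquad Y=|k|+\mathbf 1_{r\ge t/2,\ t\ge t_1}\,\frac1s\int_{\sqrt{2r+1}}^s|k|_1(s',x)\,ds'.
\]
By \eqref{eq:pointwise} we have $|\mathcal L_Z^IH|_1\lesssim|Z^{\le|I|}h|_1$. So \eqref{eq:Y} follows from \eqref{eq:B1} and Minkowski's inequality, and the bound on $[\mathcal L_Z^{\le5}H]$ follows from \eqref{eq:pointwise}.

Next, \eqref{eq:W} and \eqref{eq:pointwise} give $s^2|Z^{\le4}\cP h|\lesssim\eps_1^2t^{-1}s^{2\delta}\cdot(t/s^2+s^2/t^2)\lesssim\eps_1^2t^{-1}s^{2\delta}$. Hence by \eqref{eq:comm} and \eqref{eq:hess},
\[
|Z^{\le4}h|_2\lesssim\eps_1t^{-1}s^{2\delta}+\eps_1|Z^{\le4}h|_2.
\]
We absorb the last term. Finally $|SH|_1\lesssim|h|_2$, which gives the bound on $[SH]$.
\end{proof}

We now prove the two sharp estimates.

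\begin{prop}\label{prop:KGdecay}
We have $|\partial^{\le4}\phi|\lesssim\eps_1t^{-3/2}$.
\end{prop}

\begin{proof}
Let $\psi=\partial^\alpha\phi$ with $|\alpha|\le4$. By \eqref{eq:KG} and \eqref{eq:pointwise},
\[
t^{\frac32}|\cP\psi-(1+H_0)\psi|\lesssim\eps_1s^{-\frac32+2\delta}.
\]
Fix a ray from the origin, along which $t/s$ and $q/s$ are constant, and let $\Phi(s)=t^{3/2}\psi$. Then
\[
t^{\frac32}\Box\psi=-\Phi''+\tfrac34s^{-2}\Phi+s^{-2}t^{\frac32}\Delta_\HH\psi=-\Phi''+O(\eps_1s^{-2+\delta}).
\]
We also have $|Z^{\le1}\psi|_1\lesssim q|\partial Z^{\le1}\psi|+|Z^{\le2}\psi|\lesssim\eps_1qt^{-3/2}s^\delta$, and $q[H]\lesssim\eps_1s^{2\delta}$ by \eqref{eq:Hlow}. With $H^{ss}=H(ds,ds)$, the remark before \eqref{eq:hess} gives
\[
t^{\frac32}H^{\mu\nu}\partial_\mu\partial_\nu\psi=H^{ss}\Phi''+O(\eps_1s^{-2+3\delta}).
\]
Altogether,
\[
(1-H^{ss})\Phi''+(1+H_0)\Phi=O(\eps_1s^{-\frac54}).
\]
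The coefficients are close to $1$. Their derivatives are $O(s^{-1}([SH]+|Sh|))$. By \eqref{eq:Hlow} these have integral $O(\eps_1)$ over the part of the ray in $\{q\ge1\}$, because $\int q^{-1}ds/s\le1$ there. The ray enters $\{q\ge1,\ s\ge t_0\}$ with $|\Phi|+|\Phi'|\lesssim\eps$. Gr\"onwall's lemma for $(1-H^{ss})\Phi'^2+(1+H_0)\Phi^2$ gives $|\Phi|\lesssim\eps_1$.
\end{proof}

The second estimate adapts the integration along characteristics in \cite{LR}.

\begin{prop}\label{prop:gamma}
Let $\gamma_{\lambda\mu\nu}=\partial_\lambda h_{\mu\nu}-\partial_\mu h_{\lambda\nu}$. Then $|\partial^{\le2}\gamma|\lesssim\eps_1t^{-1}$.
\end{prop}

\begin{proof}
For $q\ge t^{1/4}$ this follows from \eqref{eq:pointwise}. So we work in $\mathcal W=\{2\le q\le t^{1/4},\ t\ge t_1\}$. Let $\psi_{\mu\nu}=\partial^\alpha h_{\mu\nu}$ with $|\alpha|\le2$. By \eqref{eq:split} and \eqref{eq:pointwise}, replacing $\partial_\lambda$ by $\zeta_\lambda\partial_t$ in any derivative of $h$ of order at most five costs $O(\eps_1t^{-2+\delta})$. Applying \eqref{eq:dtk} to $H$ and its derivatives, and using the explicit form of $g_M$, we find
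\[
H^{\zeta\zeta}=-4M/r+O(\eps_1t^{-\frac74+\delta}),\qquad(\partial^\beta H)^{\zeta\zeta}=O(\eps_1t^{-2+\delta})\quad(1\le|\beta|\le2).
\]
We apply $\partial^\alpha$ to \eqref{eq:W}. The commutator, the null forms, the cubic terms and $\cQ_2$ contribute $O(\eps_1t^{-3+3\delta})$. Up to the same error, $\partial^\alpha P(\partial_\mu h,\partial_\nu h)=\zeta_\mu\zeta_\nu p$ for a scalar function $p$.

Let $\Xi=(\partial_t-\partial_r)(r\psi)$. Then
\[
r\Box\psi=-(\partial_t+\partial_r)\Xi+r^{-1}\Delta_{\mathbb S^2}\psi,\qquad|\Xi-2r\partial_t\psi|+|\partial_t\Xi-2r\partial_t^2\psi|\lesssim\eps_1t^{-1+\delta},
\]
and $|\Delta_{\mathbb S^2}\psi|\lesssim|Z^{\le2}\psi|$. With $X=(1+2M/r)\partial_t+\partial_r$ we obtain
\[
X\Xi_{\mu\nu}=-r\zeta_\mu\zeta_\nu p+O(\eps_1t^{-\frac32}).
\]
Since $X\zeta=0$, it follows that $X(\zeta_\lambda\Xi_{\mu\nu}-\zeta_\mu\Xi_{\lambda\nu})=O(\eps_1t^{-3/2})$. The past directed integral curves of $X$ stay in $\Omega_T$. They leave $\mathcal W$ through $q=2$, $q=t^{1/4}$ or $t=t_1$, and there $|\Xi|\lesssim\eps_1$. Hence $\zeta_\lambda\Xi_{\mu\nu}-\zeta_\mu\Xi_{\lambda\nu}=O(\eps_1)$ in $\mathcal W$. This quantity equals $2r\partial^\alpha\gamma_{\lambda\mu\nu}+O(\eps_1t^{-1+\delta})$.
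\end{proof}

\begin{cor}\label{cor:connection}
We have $|\omega_\pm|+|w|+|\nabla w|\lesssim\eps_1t^{-1}$ in $\Omega_T$. The connection form of the symmetric coframe of $g$ obeys the same bound.
\end{cor}

\begin{proof}
For a metric $\eta+k$, the connection form of the symmetric coframe has linear part $\frac12(\partial_bk_{a\nu}-\partial_ak_{b\nu})dx^\nu$. Hence the linear parts of all these quantities involve only $\partial^{\le2}\gamma$ and $\partial^{\le3}\phi$. The nonlinear parts are $O(\eps_1^2t^{-2+2\delta})$ by \eqref{eq:pointwise}.
\end{proof}

\section{Energy Estimates in \texorpdfstring{$H^N$}{HN}}\label{sec:energy}
Tensors are measured by their frame components. On a slab $\{\rho-1\le\tau\le\rho\}$ with $t_1\le\rho\le T$, every tensor $\psi$ satisfies $\norm\psi_{L^\infty}\lesssim\norm{\nabla^{\le3}\psi}_{L^2}$. For $0\le j\le k$ it also satisfies
\begin{equation}\label{eq:GN}
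\norm{\nabla^{\le j}\psi}_{L^{2k/j}}\lesssim_k\norm\psi_{L^\infty}^{1-\frac jk}\norm{\nabla^{\le k}\psi}_{L^2}^{\frac jk},\qquad\norm{\nabla^{\le j}\psi}_{L^\infty}\lesssim_k\norm\psi_{L^\infty}^{1-\frac jk}\norm{\nabla^{\le k}\psi}_{L^\infty}^{\frac jk}.
\end{equation}
Indeed, the slabs are uniformly Lipschitz and the metric is bounded in $C^4$. The Euclidean inequality $\norm f_{W^{1,p}}^2\lesssim\norm f_{L^{p_0}}\norm f_{W^{2,p_1}}$, $\frac2p=\frac1{p_0}+\frac1{p_1}$, therefore applies to the components of $\nabla^{\le j-1}\psi$. It shows that the left sides of \eqref{eq:GN} are log-convex in $j$ up to constants. The same holds for the connection $\tilde\nabla$ of $g$.

\begin{prop}\label{prop:energy}
Let $\mathsf E_k(\rho)=\int_{\tau=\rho}|\nabla^{\le k}w|^2dx$. For every $k$ and $t_1\le\rho\le T$,
\[
\mathsf E_k(\rho)\le C_k\,\rho^{C_k\eps_1}\sup_{t_1-1\le\rho'\le t_1}\mathsf E_k(\rho').
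\]
\end{prop}

\begin{proof}
Since $\Psi$ is equivariant, \eqref{eq:first} is the tensor equation $e^a\wedge\Psi'(w)\nabla_aw=\cS(\Psi(w))$. We apply $\nabla^j$ with $j\le k$ and commute derivatives. The curvature of $\nabla$ is a component of $\Psi(w)$. So $v=\nabla^jw$ satisfies
\[
e^a\wedge\Psi'(w)\nabla_av=\cS'(0)v+\mathcal R_j.
\]
Here $\mathcal R_j$ is a sum of products of at least two factors $\nabla^iw$, with coefficients smooth in $w$. Each factor has $i\le j$, and the total order is at most $j+1$. H\"older's inequality and \eqref{eq:GN} for $\psi=(w,\nabla w)$ give, on each slab,
\[
\norm{\mathcal R_j}_{L^2}\lesssim_k\norm{\nabla^{\le1}w}_{L^\infty}\norm{\nabla^{\le k}w}_{L^2}\lesssim\eps_1\rho^{-1}\norm{\nabla^{\le k}w}_{L^2}.
\]
Let $J=A_w^a(v,v)E_a$, summed over the $j$ additional frame indices of $v$. By Proposition \ref{prop:sym} (1) and (3),
\[
\dv J=2\cN_w(\cS'(0)v+\mathcal R_j,v)+O\big((|\omega_-|+|\nabla w|)|v|^2\big)=O\big(\eps_1t^{-1}|v|^2+|\mathcal R_j||v|\big),
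\]
where we used Corollary \ref{cor:connection}. By Proposition \ref{prop:sym} (2), the flux of $J$ through a level set of $\tau$ is comparable to $\int|v|^2$. There is no contribution from spatial infinity, where the solution is Schwarzschild. We integrate, cover the domain by slabs and sum over $j$ to get
\[
\mathsf E_k(\rho)\lesssim_k\mathsf E_k(t_1)+\eps_1\int_{t_1-1}^\rho\mathsf E_k(\rho')\,\frac{d\rho'}{\rho'}.
\]
Gr\"onwall's lemma concludes the proof.
\end{proof}

It remains to convert this into bounds in coordinates. Here a fixed polynomial loss is harmless.

\begin{cor}\label{cor:high}
We have $|\partial^{\le N_1}(h,\phi)|\lesssim\eps t^4$ in $\Omega_T$. Every derivative of $(h,\phi)$ is bounded in terms of the data and an upper bound for $T$.
\end{cor}

\begin{proof}
By Proposition \ref{prop:energy}, \eqref{eq:start} and Sobolev embedding, $|\nabla^{\le N_2}w|\lesssim\eps t^{1/10}$. Let $n=N_1+8$ and $\vartheta=2(n+2)/N_2$, so that $n\vartheta\le\frac1{10}$. By \eqref{eq:GN} and Corollary \ref{cor:connection}, $|\nabla^{\le n+2}w|\lesssim\eps_1t^{-1+\vartheta}$. The tensors $\phi$ and $g-g_-$ are equivariant functions of $w$ vanishing at $0$. Hence
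\[
|\tilde\nabla^{\le n}\phi|+|\tilde\nabla^{\le n}\Riem(g)|\lesssim\min\big\{\eps t^{\frac1{10}},\,\eps_1t^{-1+\vartheta}\big\}.
\]

Let $\xi_j=\tilde\nabla^jx^\mu$, so that $|\xi_1|\lesssim1$. Since $\Box_gx^\mu=0$, the tensor $\tilde\nabla^\alpha\tilde\nabla_\alpha\xi_j$ is a sum of contractions of $\tilde\nabla^{j-i}\Riem(g)\otimes\xi_i$ with $1\le i\le j$. We use the standard energy estimate for tensor wave equations in the symmetric frame of $g$, whose connection form is $O(\eps_1/t)$. For $y_j(\rho)=\norm{\xi_{j+1}}_{L^2(\tau=\rho)}$ and $1\le j\le n$ it gives
\[
y_j(\rho)\lesssim\eps+\int_{t_1}^\rho\Big(\eps_1\rho'^{-1}y_j+\eps_1\rho'^{-1+\vartheta}\sum_{1\le i<j}y_i+\eps\rho'^{\frac85}\Big)d\rho'.
\]
The last term comes from $\xi_1$, the non-Schwarzschild part of the slice having volume $O(\rho'^3)$. By induction $y_j\lesssim\eps\rho^{13/5+j\vartheta}\le\eps\rho^3$.

Thus $X=(\phi,\xi_2)$ satisfies $|X|\lesssim1$ and $|\tilde\nabla^{\le N_1}X|\lesssim\eps t^3$. The components of $-\xi_2$ are the Christoffel symbols of $g$. So $\partial^\alpha\phi$ and $\partial^\alpha\partial h$ are sums of products of components of $\tilde\nabla^iX$, of total order at most $|\alpha|$, with bounded coefficients. By the second inequality in \eqref{eq:GN} they are $O(\eps t^3)$ for $|\alpha|\le N_1$. An integration in $t$ bounds $h$. On a bounded time interval the same argument applies at every order, with no need for smallness.
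\end{proof}

\section{Weighted Estimates}\label{sec:weighted}
We now improve \eqref{eq:B1}. Energy identities are integrated over $\Omega_T\cap\{q\ge1,\ t_0\le s'\le s\}$. This region is bounded by $\cH_{t_0}$, by $\cH_s$, by a part of the cone $\{q=1\}$, and by a part of the future boundary $\{\tau=T\}$. We write $\mathfrak g^{\mu\nu}=\eta^{\mu\nu}+H^{\mu\nu}$, so that $\cP=\partial_\mu\mathfrak g^{\mu\nu}\partial_\nu$.

\begin{lem}\label{lem:morawetz}
Assume that $|\psi|+t|\partial\psi|\lesssim\eps/t$ on $\{q=1\}$ and on $\cH_{t_0}$. There is an energy $E(s)\sim\norm{t^{-1/2}|\psi|_1}_s^2$ such that
\[
E(s)\le C\eps^2\log s+\int_{t_0}^s\Big(\tfrac32\delta_0E(s')+CE(s')^{\frac12}\norm{t^{-\frac12}s'^2\cP\psi}_{s'}\Big)\frac{ds'}{s'}.
\]
\end{lem}

\begin{proof}
Let $u=t\psi$, so that $|u|_1\sim t|\psi|_1$, and define
\[
J^\mu=t^{-2}\Big(\mathfrak g^{\mu\nu}\partial_\nu u\,Su-\tfrac12x^\mu\big(\mathfrak g^{\alpha\beta}\partial_\alpha u\,\partial_\beta u+(2t^{-2}+\delta_0^2s^{-2})u^2\big)\Big).
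\]
We have $\partial_\mu(t^{-2}\mathfrak g^{\mu\nu}\partial_\nu u)=t^{-1}\cP\psi+2(1-H^{00})t^{-4}u$. The weights $t^{-2}$ and $t^{-2}(2t^{-2}+\delta_0^2s^{-2})$ are homogeneous of degrees $-2$ and $-4$. Therefore
\begin{equation}\label{eq:divJ}
\partial_\mu J^\mu=\big(t^{-1}\cP\psi-2H^{00}t^{-4}u-\delta_0^2t^{-2}s^{-2}u\big)Su-\tfrac12t^{-2}(SH^{\alpha\beta})\partial_\alpha u\,\partial_\beta u.
\end{equation}
Let $E(s)=-\int_{\cH_s}(s/t)J^\mu\partial_\mu s\,dx$. Since $[H]\lesssim\eps_1$,
\[
E(s)=\frac12\int_{\cH_s}t^{-3}\Big((Su)^2+|\nabla_\HH u|^2+(2s^2t^{-2}+\delta_0^2)u^2+O(\eps_1|u|_1^2)\Big)dx,
\]
which has the stated size. Both $S$ and $d\tau$ are timelike for $g$, so the flux through $\{\tau=T\}$ has the good sign by the dominant energy condition. On $\{q=1\}$ we have $x^\mu\zeta_\mu=1$, hence $|J^\mu\zeta_\mu|\lesssim\eps^2t^{-3}$, and the flux there is $O(\eps^2\log s)$.

The volume element is $(s'^2/t)\,dx\,ds'/s'$. The term with $\delta_0^2$ in \eqref{eq:divJ} thus contributes at most $(\delta_0+C\eps_1)E$, by the inequality $\delta_0^2|u\,Su|\le\frac{\delta_0}2((Su)^2+\delta_0^2u^2)$. The terms with $H^{00}$ and $SH$ contribute $O(\eps_1E)$ by \eqref{eq:Hlow}.
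\end{proof}

\begin{prop}\label{prop:massless}
For $k\le8$ we have $\norm{t^{-1/2}|Z^{\le k}h|_1}_s\lesssim(\eps+\eps_1^{3/2})s^{\delta_k}$.
\end{prop}

\begin{proof}
It suffices to show that
\begin{equation}\label{eq:goal}
\norm{t^{-\frac12}s^2\cP Z^{\le k}h}_s\lesssim\eps_1^2s^{\delta_k}.
\end{equation}
Indeed, the last term in Lemma \ref{lem:morawetz} is then $O(\eps_1^3s'^{2\delta_k})$, and the claim follows from Gr\"onwall's lemma because $\frac32\delta_0<2\delta_k$.

\pstep{Step 1: The massive source} We apply \eqref{eq:moser} to $\cQ_2$. By Proposition \ref{prop:KGdecay} we have $t^{-1/2}s^2|\partial^{\le2}\phi|\lesssim\eps_1$ and $s^2|\partial^{\le2}\phi|^2\lesssim\eps_1^2s^{-1}$. With \eqref{eq:B1} and \eqref{eq:L2more} we obtain
\[
\norm{t^{-\frac12}s^2Z^{\le k}\cQ_2}_s\lesssim\eps_1^2s^{\delta_k}+\eps_1^3s^{-1+\delta}.
\]

\pstep{Step 2: The semilinear terms} We claim that
\begin{equation}\label{eq:F}
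F=c(x/t)\,\gamma\,\gamma+c(x/t,h)\,\bar\partial h\,\partial h+c(x/t,h)\,h\,\partial h\,\partial h.
\end{equation}
By \eqref{eq:split} and a partition of unity in $x/t$, it is enough to check this for $P(\partial_th,\partial_th)$ in the region $r\ge t/2$. Put $\dot h=\partial_th$ and $k'=\dot h-\dot h_{00}\,\zeta\otimes\zeta$. Since $\zeta_0=1$, the components of $k'$ are linear combinations of
\[
\zeta_\lambda\dot h_{\mu\nu}-\zeta_\mu\dot h_{\lambda\nu}=\gamma_{\lambda\mu\nu}+\bar\partial h.
\]
As $\zeta$ is null, $P(\dot h,\dot h)=P(k',k')-\dot h_{00}\dot h^{\zeta\zeta}$. Finally $H^{\zeta\zeta}=-h^{\zeta\zeta}+O(h^2)$, so \eqref{eq:gauge} and \eqref{eq:split} give $\dot h^{\zeta\zeta}=c\,\bar\partial h+c\,h\,\partial h$. This proves \eqref{eq:F}.

For the first term in \eqref{eq:F} we use \eqref{eq:moser}, Proposition \ref{prop:gamma} and \eqref{eq:one}:
\[
\norm{t^{-\frac12}s^2Z^{\le k}(c\,\gamma\,\gamma)}_s\lesssim\eps_1\norm{t^{-\frac12}q\,\partial Z^{\le k}h}_s\lesssim\eps_1^2s^{\delta_k}.
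\]
In the other two we use the Leibniz rule. At most one factor carries more than four boosts. By \eqref{eq:one} and \eqref{eq:pointwise}, their contribution to $s^2|Z^{\le k}F|$ is at most a constant times
\[
\big((t/s)\,\eps_1t^{-1}s^\delta+(t/s)^2\eps_1^2t^{-2}s^{2\delta}\big)|Z^{\le k}h|_1\lesssim\eps_1|Z^{\le k}h|_1.
\]
Together with Step 1, this gives $\norm{t^{-1/2}s^2Z^{\le k}\cP h}_s\lesssim\eps_1^2s^{\delta_k}$.

\pstep{Step 3: The commutator} Let $k\ge1$ and $D_k=\norm{t^{-1/2}|Z^{\le k-1}h|_2}_s$. By \eqref{eq:hess}, $s^2$ times a term of the sum in \eqref{eq:comm} is bounded by $C[\mathcal L_Z^{I_1}H]\,|Z^{I_2}h|_2$ with $|I_2|\le k-1$. If $|I_1|\le5$, then $[\mathcal L_Z^{I_1}H]\lesssim\eps_1$. Otherwise $|I_2|\le2$, and Lemma \ref{lem:gauge} gives
\[
[\mathcal L_Z^{I_1}H]\,|Z^{I_2}h|_2\lesssim\eps|Z^{I_2}h|_2+\eps_1s^{-1+2\delta}Y_{I_1}.
\]
Hence
\[
\norm{t^{-\frac12}s^2\cP Z^{\le k}h}_s\lesssim\eps_1^2s^{\delta_k}+\eps_1D_k.
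\]
On the other hand, $s^2|\Box\psi|\lesssim s^2|\cP\psi|+\eps_1|\psi|_2$ by \eqref{eq:hess}. Thus $D_k\lesssim\eps_1s^{\delta_k}+\eps_1D_k$. We absorb the last term and obtain \eqref{eq:goal}.
\end{proof}

\begin{prop}\label{prop:massive}
For $k\le8$ we have $\norm{\partial^{\le2}Z^{\le k}\phi}_s\lesssim(\eps+\eps_1^{3/2})s^{\delta_k}$.
\end{prop}

\begin{proof}
It suffices to bound $\psi=Z^I\partial^\alpha\phi$ for $|I|\le k$ and $|\alpha|\le2$. Let $f=\cP\psi-(1+H_0)\psi$.

\pstep{Step 1: The energy inequality} The current
\[
\mathfrak g^{\mu\nu}\partial_\nu\psi\,\partial_t\psi-\tfrac12\delta_0^\mu\big(\mathfrak g^{\alpha\beta}\partial_\alpha\psi\,\partial_\beta\psi+(1+H_0)\psi^2\big),
\]
in which $\delta_0^\mu$ is the Kronecker symbol, has divergence $f\partial_t\psi+O(|\partial h||\partial^{\le1}\psi|^2)$. It vanishes on $\{q=1\}$, and its flux through $\{\tau=T\}$ has the good sign. Its flux through $\cH_s$ is $E_0(s)+O(\int|h||\partial^{\le1}\psi|^2dx)$, where
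\[
E_0(s)=\frac12\int_{\cH_s}\big(\psi^2+(s/t)^2(\partial_t\psi)^2+t^{-2}|Z\psi|^2\big)dx.
\]
By Lemma \ref{lem:interp}, the error in the flux is $O(\eps_1^3s^{-1+3\delta})$, and the error in the divergence has integral $O(\eps_1^3)$. Since $dt\,dx=(s/t)\,ds\,dx$, we get
\[
\norm\psi_s\lesssim E_0(s)^{\frac12}\lesssim\eps+\eps_1^{\frac32}+\int_{t_0}^s\norm f_{s'}ds'.
\]
It remains to prove that $\norm f_s\lesssim\eps_1^2s^{-1+\delta_k}$.

\pstep{Step 2: Integrable terms} By \eqref{eq:KG},
\[
(\cP-1-H_0)\partial^\alpha\phi=c(\partial^{\le3}h)\,\partial^{\le3}\partial h\,\partial^{\le3}\phi+\cQ_8.
\]
We apply $Z^I$ to the right side and use \eqref{eq:moser} and Lemma \ref{lem:interp}. We have $|\partial^{\le3}\partial h|\lesssim\eps_1s^{-2+\delta}$ and $t^{1/2}q^{-1}|\partial^{\le3}\phi|\lesssim\eps_1s^{-2+\delta}$, so the first term contributes $O(\eps_1^2s^{-2+3\delta})$. The second contributes $O(\eps_1^2s^{-3/2+3\delta})$.

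\pstep{Step 3: Borderline terms} By \eqref{eq:comm}, the rest of $f$ is bounded by a sum of terms
\[
|Z^{\le k_1}h|\,|\partial^{\le4}Z^{\le k_2}\phi|,\qquad k_1+k_2\le k,\quad k_2\le k-1.
\]
If $k_1=k$, then $k_2=0$, and Proposition \ref{prop:KGdecay} bounds the norm by $C\eps_1\norm{t^{-3/2}Z^{\le k}h}_s\lesssim\eps_1^2s^{-1+\delta_k}$.

Suppose that $k_1\le k-1$. By \eqref{eq:one} and \eqref{eq:B1}, on a dyadic piece $\norm{Z^{\le j+1}h}_{L^2}\lesssim\eps_1\lambda^{3/2}s^{-1+\delta_j}$ for $j\le8$. So \eqref{eq:agmon} gives
\[
|Z^{\le k-1}h|\lesssim\eps_1s^{-1+(\delta_{k-1}+\delta_k)/2}.
\]
We bound the other factor by \eqref{eq:L2more}. This suffices, because $\frac12(\delta_{k-1}+\delta_k)+\delta_{k-1}+\frac12\delta_0\le\delta_k$.
\end{proof}

\section{Algebraic Identities and the Symmetrizer}\label{sec:algebra}
This section proves Proposition \ref{prop:sym}.

\subsection{The Relations}
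Let $\mathfrak F$ be the free graded commutative algebra generated by $e_\pm^a$ and $K^{ab}$ in degree one and by $R_\pm^{ab}$ in degree two. Elements of degree larger than four are \emph{not} set to zero. Let $\dd$ be the derivation of degree one defined by $\dd e_-=0$ and $\dd U=\cS(U)$. On a solution it is the covariant exterior derivative of $\omega_-$. Put $\cB_\pm=R_\pm e_\pm$. We call
\[
\sigma,\quad\dd\sigma,\quad V,\quad\dd V,\quad\cB_\pm^a,\quad\cE_a^\pm
\]
the \emph{relations}. The first four are the bimetric analogues of the covariant constraints in \cite{DSWZ}.

\begin{lem}\label{lem:identity}
In $\mathfrak F$ we have $\dd L=\sigma V$ and
\begin{equation}\label{eq:six}
\sum_\pm\cB_\pm^a\wedge\cE_a^\pm+\dd\sigma\wedge V+\sigma\wedge\dd V=0.
\end{equation}
The ideal generated by the relations is preserved by $\dd$. In spacetime, the first three equations in \eqref{eq:forms} imply that all relations vanish.
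\end{lem}

\begin{proof}
We start from
\begin{equation}\label{eq:schouten}
\br{(Ke_+)e_-e_-e_-}=\tfrac32\,\sigma\br{Ke_-e_-}.
\end{equation}
By linearity in $K$ and Lorentz invariance, it suffices to check this when the only nonzero components are $K^{23}=-K^{32}$. Both sides then equal $6K^{23}\sigma e_-^0e_-^1$. We replace $e_-$ by $e_-+ze_+$, which leaves $\sigma$ unchanged, and compare powers of $z$. This gives
\[
\br{(Ke_+)e_+^{p-1}e_-^{4-p}}=\tfrac{4-p}2\,\sigma\br{Ke_+^{p-1}e_-^{3-p}},
\]
and hence $\dd W=\sigma V$. The derivation $\dd$ annihilates $e_-$ and $R_-$, and it acts on $e_+$ and $R_+$ as the infinitesimal rotation by $-K$. So it annihilates the two Einstein--Hilbert terms, and $\dd L=\sigma V$.

A direct computation on the generators gives
\begin{equation}\label{eq:dsquare}
\dd^2e_\pm=R_-e_\pm-\cB_\pm,\qquad\dd^2K=[R_-,K],\qquad\dd^2R_\pm=[R_-,R_\pm].
\end{equation}
On Lorentz invariant elements we therefore have $\dd^2=-\sum_\pm\cB_\pm^a\,\partial/\partial e_\pm^a$. Applied to $L$, this is \eqref{eq:six}. It also shows that $\dd^2\sigma$ and $\dd^2V$ lie in the ideal. Next, $\dd\cB_-=0$ and $\dd\cB_+=-K\cB_+$. Differentiating $\dd L=\sigma V$ with respect to $e_\pm^a$ gives
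\[
\dd\cE_a^-=e_{+a}V-\sigma\frac{\partial V}{\partial e_-^a},\qquad\dd\cE_a^+=K^b{}_a\cE_b^+-e_{-a}V-\sigma\frac{\partial V}{\partial e_+^a}.
\]
So the ideal is preserved. In spacetime, $\sigma=0$ and $\cE^-=0$ imply $e_{+a}V=0$ for all $a$, that is $V=0$. Then $\dd\sigma=\dd V=0$, and $\cB_\pm=0$ is the first Bianchi identity.
\end{proof}

From now on we evaluate elements of $\mathfrak F$ in $\Lambda\R^4$, with $e_-=e$ the standard basis and $U\in\R^{112}$. Let $\cM$ be the set of small $U$ at which all relations vanish. We write $K_{ab}=K_{c,ab}e^c$ and
\[
\bar R=a_+R_++a_-R_-,\qquad C=R_+-R_-.
\]

\begin{lem}\label{lem:manifold}
The set $\cM$ is a manifold of dimension $45$. Its tangent space $\cV$ at $0$ is described as follows:
\begin{itemize}
\item $\theta$ is symmetric and trace-free;
\item $K_{[c,ab]}=0$ and $K^a{}_{,ab}=0$;
\item $\bar R$ and $C$ are algebraic curvature tensors with $\Ric(\bar R)=0$ and $\Ric(C)=-\theta$.
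\end{itemize}
\end{lem}

\begin{proof}
The twelve equations $e_{\pm[a}\cE^\pm_{b]}=0$ follow from $\sigma=0$ and $\cB_\pm=0$. Indeed, $\cB_\pm=0$ makes the Einstein tensors symmetric. The identity $\dd W=\sigma V$ is linear in $K$, so it says that $W$ is stationary under rotations of $e_+$ where $\sigma=0$. By Lorentz invariance the same holds for $e_-$.

This leaves $6+4+4+1+32+20=67$ equations. We linearize them at $0$. The relation $\sigma$ makes $\theta$ symmetric. The relations $\dd\sigma=K_{ab}e_+^ae_-^b$ and $V$ give the eight conditions on $K$. The relations $\cB_\pm$ make $R_\pm$ curvature tensors. By \eqref{eq:EV} and \eqref{eq:hodge}, the relations $\cE^\pm$ give $G(\bar R)=0$ and $G(C)=-(\theta-\eta\tr\theta)$. Finally $\dd V$ gives $\Scal(C)=0$, that is $\tr\theta=0$. The kernel has dimension $9+16+10+10=112-67$, so the implicit function theorem applies.
\end{proof}

The space $\cV$ is Lorentz invariant, and by complete reducibility it has an invariant complement. Writing $\cM$ as a graph over $\cV$ along this complement defines the equivariant map $\Psi$. By Lemma \ref{lem:identity}, solutions with small $U$ take values in $\cM$.

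\subsection{The Symmetrizer}
We write \eqref{eq:six} as $\sum\cA\wedge\cA^*=0$, where $(\cA,\cA^*)$ runs over the pairs $(\cB_\pm^a,\cE_a^\pm)$, $(\dd\sigma,V)$ and $(\sigma,\dd V)$. Fix a future unit timelike vector $Y\in\R^4$, and let $\iota$ denote contraction with $Y$. Let $y$ run over the generators $e_+,K,R_\pm$, with degrees $|y|$. For $U\in\cM$, a relation $\cA$ and any collection of forms $\Theta=(\Theta_y)$, set
\[
\cA'\Theta=\sum_y\Theta_y\wedge\frac{\partial\cA}{\partial y}(U),\qquad\cA[\Theta]=-\sum_y(-1)^{|y|}\,\Theta_y\wedge\iota\frac{\partial\cA}{\partial y}(U).
\]
Clearly $\cA[\xi\wedge\Theta]=\xi\wedge\cA[\Theta]$ for a one-form $\xi$. If $\dot U\in T_U\cM$, then $\cA'\dot U=0$, and contracting this equation gives
\begin{equation}\label{eq:two}
\cA[\dot U]=\cA'(\iota\dot U).
\end{equation}
For $U=\Psi(w)$ and $\dot U=\Psi'(w)v$ we define
\begin{equation}\label{eq:N}
\cN_w^Y(\Theta,v)\,\vol=\frac14\sum\Big(\cA[\Theta]\wedge\iota\,\cA^*[\dot U]+\iota\,\cA[\dot U]\wedge\cA^*[\Theta]\Big)-\kappa\br{Y(\Theta_KY)(\dot KY)e}.
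\end{equation}
We let $\cN_w$ be the sum of $\cN_w^Y$ over four linearly independent vectors $Y$.

\begin{proof}[Proof of Proposition \ref{prop:sym}]
It remains to verify (1)--(3).

\pstep{Step 1: Symmetry} Let $\dot U_1,\dot U_2\in T_U\cM$. For each pair put $F_i=\cA[\dot U_i]$ and $G_i=\cA^*[\dot U_i]$. These forms have degrees $p$ and $4-p$, with $p\in\{1,2\}$. We adjoin to $\mathfrak F$ new generators $y_1,y_2$ of degree $|y|-1$, and apply the two odd derivations $y\mapsto y_1$ and $y\mapsto y_2$ to \eqref{eq:six}. The result is an identity of degree four. We evaluate it at $U$ with $y_i=\iota\dot y_i$. Terms in which $\cA$ or $\cA^*$ is not differentiated vanish on $\cM$. By \eqref{eq:two}, what remains is
\begin{equation}\label{eq:lagr}
\sum(-1)^p\big(F_1\wedge G_2-F_2\wedge G_1\big)=0.
\end{equation}
For any one-form $\xi$, contraction of the vanishing five-form $\xi F_1G_2$ gives
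\[
\xi F_1\wedge\iota G_2-\iota F_1\wedge\xi G_2=(-1)^p\,\xi(Y)\,F_1\wedge G_2.
\]
We subtract the same identity with $1$ and $2$ exchanged and sum over the pairs. By \eqref{eq:lagr}, the expression $\sum(\xi F_1\wedge\iota G_2+\iota F_2\wedge\xi G_1)$ is symmetric in $1,2$. The last term in \eqref{eq:N}, with $\Theta=\xi\wedge\dot U_1$, is also symmetric. This proves (1).

\pstep{Step 2: The forms at the vacuum} Let $w=0$ and $v=(\theta,K,R_+,R_-)\in\cV$. By Lorentz covariance we may compute in a frame with $Y=E_0$. Put
\[
A=\theta_0,\qquad B=K_{0b}e^b=\tfrac12K_{0,ab}e^ae^b,
\]
where the second expression for $B$ uses $K_{[c,ab]}=0$. Recall that $*B=\frac14\epsilon_{abcd}B^{ab}e^ce^d$. From \eqref{eq:hodge}, \eqref{eq:two} and Lemma \ref{lem:manifold} we get
\begin{equation}\label{eq:table}
\begin{aligned}
\sigma[v]&=A,&(\dd V)[v]&=-2\kappa\,\epsilon_{0dab}C^{ab}e^d=-4\kappa*A,\\
(\dd\sigma)[v]&=2B,&V[v]&=2\kappa\,\epsilon_{0dab}K^{ab}e^d=4\kappa*B,\\
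\cB_\pm^i[v]&=-(R_\pm)_{i0},\qquad&\cE_i^\pm[v]&=-2\epsilon_{i0cd}\big(a_\pm R_\pm^{cd}\pm2\kappa\,\theta^ce^d\big).
\end{aligned}
\end{equation}
The components $\cB_\pm^0[v]$ and $\cE_0^\pm[v]$ vanish. Since $R_\pm=\bar R\pm a_\mp C$,
\begin{align*}
\sum_\pm\cB_\pm^i[v]\otimes\cE_i^\pm[v]&=\bar R_{i0}\otimes2\epsilon_{i0cd}\bar R^{cd}+C_{i0}\otimes2\kappa\,\epsilon_{i0cd}(C^{cd}+2\theta^ce^d)\\
&=4\,\bar R_{i0}\otimes*\bar R_{i0}+4\kappa\,C_{i0}\otimes*C_{i0}.
\end{align*}
For the last equality, recall that the left and right duals of a curvature tensor agree on its Weyl part and are opposite on its trace-free Ricci part. The Ricci part of $C$ is $-\frac12(\theta^ce^d-\theta^de^c)$, so adding $2\theta^ce^d$ reverses its sign.

\pstep{Step 3: Positivity} For a $p$-form $X$ let
\[
\mathsf T_\xi(X)\,\vol=(-1)^p\big(\xi X\wedge\iota*X+\iota X\wedge\xi*X\big).
\]
This is twice the usual energy current of a scalar field ($p=1$) or a Maxwell field ($p=2$). Explicitly, $\mathsf T_{e^0}(X)=|X|^2$, while $\mathsf T_{e^j}(X)$ equals $-2X_0X_j$ for $p=1$ and $-2X_{0i}X_{ji}$ for $p=2$. In particular $\mathsf T_\xi(X)\ge(\xi_0-|\vec\xi|)|X|^2$.

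Write $K_{0i}=u_ie^0+k_{ji}e^j$. Then $\tr k=0$, $B_{0i}=u_i$ and $B_{ji}=k_{ji}-k_{ij}$. The three-form $n=\br{Y(KY)(KY)e}=\epsilon_{ijl}K_{0i}K_{0j}e^l$ satisfies
\[
e^0\wedge n=-k_{ij}k_{ji}\,\vol,\qquad e^j\wedge n=2u_ik_{ij}\,\vol.
\]
Comparing components, we see that $\xi\wedge n=\big(\mathsf T_\xi(B)-\sum_i\mathsf T_\xi(K_{0i})\big)\vol$. With Step 2 this gives
\[
\cN_0^Y(\xi\wedge v,v)=\kappa\mathsf T_\xi(A)+\kappa\mathsf T_\xi(B)+\sum_i\Big(\mathsf T_\xi(\bar R_{0i})+\kappa\mathsf T_\xi(C_{0i})+\kappa\mathsf T_\xi(K_{0i})\Big).
\]
For $\xi_0\ge|\vec\xi|$ this controls $(\xi_0-|\vec\xi|)(|\theta_aY^a|^2+|KY|^2+|\bar RY|^2+|CY|^2)$. A fixed Lorentz transformation changes $\xi_0-|\vec\xi|$ by a bounded factor. Summing over the four vectors $Y$ proves (2) for $w=0$. The general case follows by smoothness in $w$.

\pstep{Step 4: The mass terms} We take $\Theta=\cS'(0)v=(-Ke,C,0,0)$, and we put $\mathsf e_{ji}=C_{0j0i}$, which is symmetric. The forms $\cA[\Theta]$ are obtained by substituting $\Theta$ for $v$ in the first expressions in \eqref{eq:table}:
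\[
\sigma[\Theta]=-B,\qquad V[\Theta]=4\kappa*A,\qquad\cE_i^\pm[\Theta]=\pm4\kappa\,\epsilon_{i0cd}(Ke)^ce^d,
\]
and $(\dd V)[\Theta]=(\dd\sigma)[\Theta]=\cB_\pm[\Theta]=0$. We have $\iota B\wedge*A=-B\wedge\iota*A=u_iA_i\,\vol$. The coefficient of $e^0e^l$ in $(Ke)^j$ is $k_{jl}$. Hence the pairs $(\sigma,\dd V)$, $(\dd\sigma,V)$ and $(\cB_\pm,\cE^\pm)$ contribute to \eqref{eq:N}, respectively,
\[
-\kappa\,u_iA_i,\qquad2\kappa\,u_iA_i,\qquad-\kappa\,\mathsf e_{ij}k_{ij}.
\]
Since $\Ric(C)=-\theta$, we have $\sum_iC_{ij0i}=A_j$. The last term in \eqref{eq:N} is therefore
\[
-\kappa\,\epsilon_{ijl}C_{0i}K_{0j}e^l=-\kappa\,(u_iA_i-\mathsf e_{ij}k_{ij})\,\vol.
\]
The four contributions add up to zero, which proves (3).
\end{proof}

\appendix

\section{Local Existence}\label{app:local}
We prove Proposition \ref{prop:local}. As in Friedrich's reductions of the Einstein equations \cite{Fri}, we evolve the coframe, the connection and the curvature as independent unknowns, and then show that the remaining equations propagate.

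The subscript $\spa$ denotes the part of a form which does not contain $e^0$. Thus $U_\spa\in\R^{66}$. The spatial parts of the relations are $3+1+1+8+8=21$ equations for $U_\spa$. Let $\cM_\spa$ be their zero set near $0$, and let $\ell$ be their differential.

\begin{lem}\label{lem:spatial}
\begin{enumerate}
\item Let $U$ be small and let $\xi\ne0$ be a spatial one-form. Then $\ell$ maps the collections of forms divisible by $\xi$ onto the collections of forms divisible by $\xi$.
\item Near $0$, the map $U\mapsto U_\spa$ is a diffeomorphism from $\cM$ onto $\cM_\spa$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The map $\ell$ commutes with $\xi\wedge$, and surjectivity is an open condition. So we may take $U=0$ and $\xi=e^1$. Consider $\theta=\xi X$, $K=\xi\Lambda$ and $R_\pm=\xi\wedge\Upsilon_\pm$. Then $\sigma$ gives $X_2$ and $X_3$, while $\dd\sigma$ and $V$ give nonzero multiples of $\Lambda^{23}$ and $\Lambda^{01}$. For each sign, up to nonzero factors and terms in $X$, the relations $\cB^a$ and $\cE_a$ give
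\[
\Upsilon_2^{03}-\Upsilon_3^{02},\quad\Upsilon_2^{13}-\Upsilon_3^{12},\quad\Upsilon_2^{23},\quad\Upsilon_3^{23}\qquad\text{and}\qquad\Upsilon_2^{12}+\Upsilon_3^{13},\quad\Upsilon_2^{02}+\Upsilon_3^{03},\quad\Upsilon_2^{01},\quad\Upsilon_3^{01}.
\]
These linear forms are independent.

(2) By (1) for $\xi=e^1,e^2,e^3$, the map $\ell$ is surjective. So $\cM_\spa$ is a manifold of dimension $45$. It remains to check that $v\in\cV$ and $v_\spa=0$ imply $v=0$. Only $\theta_{00}$, $K_{0,ab}$ and $(R_\pm)_{0i0j}$ can be nonzero. They vanish in turn by the conditions in Lemma \ref{lem:manifold}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:local}]
We write $\omega=\omega_-$, and $D$ for its covariant exterior derivative.

\pstep{Step 1: The reduced system} In Gaussian gauge, every solution with small $U=\Psi(w)$ satisfies
\begin{equation}\label{eq:reduced}
\partial_te_i^a=\omega_i{}^a{}_0,\qquad\partial_t\omega_i=R_-(\partial_t,\partial_i),\qquad A_w^a(\nabla_aw,\cdot)=\cN_w(\cS(U),\cdot).
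\end{equation}
By Proposition \ref{prop:sym}, this is a symmetric hyperbolic system for $(e_i,\omega_i,w)$. By Lemma \ref{lem:spatial} (2), an initial data set determines the initial value of $w$. So \eqref{eq:reduced} has a unique smooth solution on a slab \cite{Kat}. This proves uniqueness.

The pair $(g_M,g_M)$ in Gaussian gauge also solves \eqref{eq:reduced}. The difference of the two solutions satisfies a linear homogeneous symmetric system whose principal part is that of the Schwarzschild solution. For $M\ge0$, the conormal $\xi=dt-(1-r_0r^{-2})dr$ of $\partial\mathcal O$ satisfies $\xi_0-|\vec\xi|\gtrsim r^{-2}$ in the Schwarzschild frame, while $|w|\lesssim Mr^{-3}$. So $\xi_aA_w^a\ge0$ by Proposition \ref{prop:sym} (2), and the energy estimate shows that the two solutions agree in $\mathcal O$. In the same way they always agree outside a compact set.

\pstep{Step 2: The defects} Define
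\[
\mathcal T=De,\qquad\mathcal F=d\omega+\omega\omega-R_-,\qquad\Theta=e^a\wedge\nabla_aU-\cS(U),\qquad\Delta=(\mathcal T,\mathcal F,\Theta).
\]
By Step 1, $\Delta$ has compact support in space. If $\Delta=0$, then $\omega$ and $\omega+K$ are torsion-free for $e$ and $e+\theta$, with curvatures $R_-$ and $R_+$. Since $U\in\cM$, we then have a solution of \eqref{eq:forms}. By \eqref{eq:reduced}, $\mathcal T$ and $\mathcal F$ are spatial and $\cN_w(\Theta,\cdot)=0$. The constraints give $\Delta_\spa=0$ initially.

We write $O(\Delta)$ for terms linear in $\Delta$ with smooth coefficients. We have
\begin{equation}\label{eq:DU}
DU=\dd U+\Theta+\mathcal T^a\wedge\iota_{E_a}U.
\end{equation}
Hence $D=\dd+O(\Delta)$ on elements of $\mathfrak F$. Since $\cB_-=0$, we get $D\mathcal T=\mathcal Fe$ and $D\mathcal F=-DR_-=O(\Delta)$. By \eqref{eq:dsquare} and $\cB_\pm=0$ we also have $D^2U=\dd^2U+O(\Delta)$. Applying $D$ to \eqref{eq:DU} now gives $D\Theta=O(\Delta)$. Altogether,
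\begin{equation}\label{eq:dDelta}
d\Delta=O(\Delta).
\end{equation}
Finally, $\nabla_aU$ is tangent to $\cM$. So for every relation $\cA$, Lemma \ref{lem:identity} gives $\cA'\Theta=-\dd\cA=0$. Thus $\Theta$ satisfies the algebraic equations
\begin{equation}\label{eq:alg}
\cA'\Theta=0\ \text{ for all relations }\cA,\qquad\cN_w(\Theta,\cdot)=0.
\end{equation}

\pstep{Step 3: The system for $z=\Theta_\spa$} A solution of \eqref{eq:alg} with $\Theta_\spa=0$ vanishes. Indeed, it has the form $e^0\wedge X$ with $\ell X=0$. By Lemma \ref{lem:spatial} (2) it equals $e^0\wedge\Psi'(w)v$ for some $v\in\cV$, and $A_w^0(v,\cdot)=0$ forces $v=0$. Hence there is a matrix $N(w)$, smooth in $w$, such that $\iota_{E_0}\Theta=N\Theta_\spa$ for all solutions of \eqref{eq:alg}. With $d_x$ the spatial exterior derivative, \eqref{eq:dDelta} and \eqref{eq:alg} give
\begin{equation}\label{eq:z}
\partial_tz=d_x(Nz)+O(\Delta),\qquad d_xz=O(\Delta),\qquad(\sigma'z)_\spa=0,\qquad\partial_t(\mathcal T,\mathcal F)=O(\Delta).
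\end{equation}

The first equation has symbol $i\mathsf K$, where $\mathsf Kz=\xi\wedge Nz$. We symmetrize it on the space
\[
\mathcal Z_\xi=\{z:\ \xi\wedge z=0,\ (\sigma'z)_\spa=0\},
\]
which in frame components does not depend on $w$ and has constant dimension for $\xi\ne0$. The map $\mathsf Cv=\xi\wedge(\Psi'(w)v)_\spa$ sends $\cV$ onto $\mathcal Z_\xi$. To see this, write $z\in\mathcal Z_\xi$ as $\xi\wedge X$. Then $\xi\wedge\ell X=0$, since only $\sigma$ has degree less than three. By Lemma \ref{lem:spatial} (1) we can modify $X$ by a multiple of $\xi$ so that $\ell X=0$.

Define $\mathsf M$ by $A_w^0(\mathsf Mv,\cdot)=-\xi_jA_w^j(v,\cdot)$. It is self-adjoint for $A_w^0$. The collection $e^0\wedge\Psi'\mathsf Mv+\xi\wedge\Psi'v$ solves \eqref{eq:alg}, and so
\[
N\mathsf Cv=(\Psi'\mathsf Mv)_\spa-\xi\wedge\iota_{E_0}\Psi'v.
\]
Multiplication by $\xi$ gives $\mathsf K\mathsf C=\mathsf C\mathsf M$. Thus $\mathsf K$ preserves $\mathcal Z_\xi\cong\cV/\ker\mathsf C$ and is self-adjoint for the quotient inner product.

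\pstep{Step 4: Vanishing of the defects} Let $\Pi$ be the orthogonal projection onto $\mathcal Z_\xi$. We extend the quotient inner product by the Euclidean one on $\mathcal Z_\xi^\perp$. This gives a smooth positive symbol $\mathsf H$ of order zero such that $\Pi\mathsf H\mathsf K\Pi$ is symmetric. The second and third equations in \eqref{eq:z} are elliptic on $\mathcal Z_\xi^\perp$, so
\[
\norm{\mathrm{Op}(1-\Pi)z}_{H^1}\lesssim\norm\Delta_{L^2}.
\]
For a large constant $C$ the quantity
\[
y(t)=\norm{\mathrm{Op}(\mathsf H^{1/2})z}_{L^2}^2+C\norm z_{H^{-1}}^2+\norm{(\mathcal T,\mathcal F)}_{L^2}^2
\]
is comparable to $\norm\Delta_{L^2}^2$. Each term of $\mathsf H\mathsf K-\Pi\mathsf H\mathsf K\Pi$ has a factor $1-\Pi$ on the left or on the right. The symbolic calculus for pseudodifferential operators \cite{Tay} and \eqref{eq:z} therefore give $|y'|\lesssim y$. Since $y$ vanishes initially, $\Delta=0$.
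\end{proof}

\section{Initial Data}\label{app:data}
We show that the hypotheses of Theorem \ref{thm:main} are met by many data with $g_+\ne g_-$. For the Einstein equations, data with Schwarzschild ends were constructed by Corvino \cite{Cor}. Operators of Bogovski\u\i\ type were applied to such problems in \cite{MOT}. A tensor is called even if its components are even functions of $x$.

\begin{prop}
Let $k_0,f_0$ be smooth, even, symmetric, trace-free and divergence-free tensors supported in $B=\{r\le r_0\}$, not both zero. For small $\eps>0$ there is a smooth initial data set satisfying \eqref{eq:small} with $C\eps$ in place of $\eps$, which is Schwarzschild outside $B$. Its spatial metrics $\gamma_\pm$ and its mass satisfy
\[
(\gamma_\pm)_{ij}=\delta_{ij}+\eps(k_0\pm a_\mp f_0)_{ij}+O(\eps^2),\qquad M=\frac{\eps^2}{64\pi}\int\big(|\nabla k_0|^2+\kappa|\nabla f_0|^2+\kappa|f_0|^2\big)dx+O(\eps^3)>0.
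\]
\end{prop}

Such tensors form an infinite-dimensional space: the linearized Cotton tensor of any odd symmetric tensor supported in $B$ is an example.

\begin{proof}
We take $e_\pm^0=0$ and $\omega_\pm^{0i}=0$. We let $e_\pm^i$ be coframes of Riemannian metrics $\gamma_\pm$ with $\sigma=0$, and $\omega_\pm^{ij}$ their connection forms. Then $V$ and $\cE_i^\pm$ vanish, since each of their terms contains a factor with an index $0$. The remaining constraints are $\mathcal C_\pm=0$, where
\[
\mathcal C_\pm\,dx=\frac{\cE_0^\pm}{2a_\pm}=\big(\Scal(\gamma_\pm)\pm2a_\mp\tr\theta+O(\theta^2)\big)dv_{\gamma_\pm}.
\]
Let $X^n$ be the space of even elements of $H^n(\R^3)$ supported in $B$, with $n=N_0+5$. Let $\chi_0$ be a radial cut-off equal to $0$ near the origin and to $1$ outside $B$. With $\gamma_0$ the Euclidean metric, we set
\[
\gamma_\pm=\gamma_0+\chi_0(\gamma_M-\gamma_0)+k\pm a_\mp f,\qquad z=(M,k,f)\in\R\times X^n\times X^n.
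\]
The map $\mathcal C(z)=(a_+\mathcal C_++a_-\mathcal C_-,\ \mathcal C_+-\mathcal C_-)\in X^{n-2}\times X^{n-2}$ is smooth near $0$, and
\[
\mathcal C'(0)z=(M\varrho+\mathsf Lk,\ \mathsf Lf+\tr f),\qquad\mathsf Lk=\partial_i\partial_j(k_{ij}-\delta_{ij}\tr k),\qquad\int\varrho=16\pi.
\]

By \cite[Theorem 3.2 and Corollary 3.4]{CM}, the Bogovski\u\i\ operator of $B$ is a pseudodifferential operator of order $-1$ which preserves support in $B$. It is a right inverse of the divergence on functions of mean zero. An even function of mean zero has vanishing first moments, so we can apply this operator twice. After symmetrizing and adjusting the trace, we obtain an operator $\mathcal G_0:X^j\to X^{j+2}$ of order $-2$ with $\mathsf L\mathcal G_0F=F$ whenever $\int F=0$. Thus $\mathcal C'(0)\circ(0,\mathcal G_0,\mathcal G_0)$ is a compact perturbation of the identity, and $\mathcal C'(0)$ has closed range.

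Suppose that a pair $(n_1,n_2)$ of even distributions in the interior of $B$ annihilates this range. Then $n_1$ is constant, and it vanishes because $\int\varrho\ne0$. Also $\partial_i\partial_jn_2=\delta_{ij}(\Delta n_2-n_2)$. Taking the trace gives $\partial_i\partial_jn_2=\frac12\delta_{ij}n_2$, and taking the curl then gives $n_2=0$. So $\mathcal C'(0)$ is surjective. Adding to $(0,\mathcal G_0,\mathcal G_0)$ a finite rank operator with smooth range, we obtain $\mathcal G$ such that $\mathcal C'(0)\mathcal G$ is invertible.

The vector $z_0=(0,k_0,f_0)$ lies in the kernel of $\mathcal C'(0)$. The implicit function theorem gives $F=O(\eps^2)$ with $\mathcal C(\eps z_0+\mathcal GF)=0$. If $F\in H^j$ with $j\ge n-2$, this equation says that $F+b\,\partial^2\mathcal G_0F\in H^{j+1}$, with a coefficient $b\in H^{j+2}_{\rm loc}$ which is $O(\eps)$ in $L^\infty$. We take difference quotients of $\partial^jF$ and absorb the leading term, whose constant does not depend on $j$. This gives $F\in H^{j+1}$, so $F$ is smooth.

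Finally we integrate the first component of $\mathcal C$. Its linear part has integral $16\pi M$. For trace-free and divergence-free $k$, the quadratic part of $\int\Scal(\gamma_0+k)\,dv$ is $-\frac14\int|\nabla k|^2$. The quadratic part of $\frac12\sum_\pm\partial W/\partial e_\pm^0$ is $\kappa((\tr\theta)^2-|\theta|^2)\,dx$, and $\theta=\frac\eps2f_0+O(\eps^2)$. This gives the formula for $M$.
\end{proof}

\end{document}
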